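\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Equivariant framings classify oriented $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite regular cover of a closed oriented $3$-manifold has a signature
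defect. This is a class function on the deck group, whose value at the
identity is Gadgil's framing invariant of the cover. We prove that these
functions determine the manifold up to orientation preserving homeomorphism.
This extends the Atiyah--Bott--Milnor classification of lens spaces to all
closed oriented $3$-manifolds, including those that cannot be told apart by
finite quotients or by quantum invariants.
\end{abstract}


\maketitle

Let $M\to N$ be a finite covering of closed, connected, oriented
$3$-manifolds. Gadgil~\cite{Ga} attached to it an integer $\F(M,N)$, the
difference between Atiyah's canonical $2$-framing~\cite{At} of $M$ and the
pullback of that of $N$. He showed that a reduction of this invariant
classifies lens spaces of odd prime order. He left open whether the many
invariants that a hyperbolic manifold acquires in this way are of any use.

If the cover is regular, given by a surjection $q\co\pi_1(N)\to Q$, then
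$\F(M,N)$ is a fixed multiple of the value at the identity of a class function
$\F_q\co Q\to\R$. We call this function the \emph{equivariant framing} of the
cover. Its other values are the signature defects of Atiyah and
Singer~\cite{AS}. Let $\F_Q(N)$ be the finite, possibly empty, set of
functions $\F_q$ as $q$ ranges over the surjections onto $Q$. We show that
these sets form a complete invariant.

\begin{theorem}\label{T:main}
Two closed, connected, oriented $3$-manifolds $N$ and $N'$ are homeomorphic as
oriented manifolds if and only if $\F_Q(N)=\F_Q(N')$ for every finite group
$Q$.
\end{theorem}

For hyperbolic manifolds, once the covers are matched, the integers $\F(M,N)$
are enough.

\begin{theorem}\label{T:integer}
Suppose $N$ is hyperbolic, or is irreducible with a hyperbolic JSJ piece.
Suppose there is an isomorphism between the profinite completions of
$\pi_1(N)$ and $\pi_1(N')$ such that $\F(M,N)=\F(M',N')$ for all corresponding
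finite covers. Then $N$ and $N'$ are homeomorphic as oriented manifolds.
\end{theorem}

For spherical manifolds Theorem~\ref{T:main} is due to Atiyah, Bott and
Milnor~\cite{AB}. To know only which sets $\F_Q(N)$ are non-empty is to know
the profinite completion of $\pi_1(N)$. This does not determine $N$, even if
$N$ is aspherical and orientations are ignored. There are counterexamples
among Seifert fibred spaces (Hempel~\cite{He}), graph manifolds
(Wilkes~\cite{Wi2}) and torus bundles (Funar~\cite{Fu}). Funar also found
pairs of distinct torus bundles with the same Reshetikhin--Turaev invariants
for all modular categories.

The completion does carry a good deal of information, and we rely on the work
of Wilton and Zalesskii~\cite{WZ1,WZ2}, Wilkes~\cite{Wi1} and Liu~\cite{Li2}.
What it loses is the position of $\Z$ in $\Zh$ along a Seifert fibre, and of
$\Z^2$ in $\Zh^2$ along a torus. The main new observation of this paper is
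that the equivariant framing recovers these. In deep covers it is a sum of
products of cotangents, and the integral points can be recognised by where
these are large.

For hyperbolic pieces we need the fact that an isomorphism of completions
comes from an isomorphism of groups (Theorem~\ref{T:hyp}). We recall that
profinite rigidity of lattices in $PSL_2(\C)$ has been announced by X.~Xu, but
have not been able to check this against a text. We therefore give a complete
proof, and claim no priority for it. The matching of periodic orbits in that
proof is Liu's idea~\cite{Li2}, and the detection of crossings by the homology
of covers goes back to Boggi and Zalesskii~\cite{BZ}. Our treatment of the
gluing of JSJ pieces is close to those in~\cite{Wi2} and~\cite{Xu}.

In section~\ref{S:defn} we define the invariant, and in section~\ref{S:prof}
we reduce to irreducible manifolds. Sections~\ref{S:seifert}, \ref{S:sol}
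and~\ref{S:graph} treat Seifert fibred spaces, Sol manifolds and graph
manifolds. Hyperbolic manifolds are considered in section~\ref{S:hyp}, and the
proofs are completed in section~\ref{S:end}. Geometrisation is used
throughout.

\section{The definition of the equivariant framing}\label{S:defn}

Let $M\to N$ be the cover given by $q\co\pi_1(N)\to Q$. As the bordism group
$\Omega_3(BQ)$ is finite, some number $k>0$ of copies of $M$ bounds a compact
oriented $4$-manifold $W$ with a free action of $Q$. Let $\Sign(g,W)$ denote
the trace of $g$ on the positive part of $H_2(W;\R)$ minus its trace on the
negative part.

\begin{definition}
The equivariant framing of the cover is the function given by
$$\F_q(g)=\tfrac1k\Sign(g,W)\quad(g\neq1),\qquad
\F_q(1)=\tfrac1k\bigl(\Sign(W)-|Q|\Sign(W/Q)\bigr).$$
\end{definition}

This is independent of $W$, by additivity of signatures and the $G$-signature
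theorem~\cite[\S\S6--7]{AS}. The canonical $2$-framing of $\del W$ is
characterised by $\Sign(W)=\frac16p_1(2TW)$, and relative Pontrjagin numbers
multiply in covers. Hence $\F_q(1)$ is $\F(M,N)$ up to a universal non-zero
factor. We omit $q$ when it is understood.

All our computations use the following form of the $G$-signature theorem.
Suppose that $M=\del W$ and that the action extends smoothly over $W$, not
necessarily freely. Then for $g\neq 1$,
\begin{equation}\label{E:sign}
\F(g)=\Sign(g,W)+\sum_x\cot\frac{\alpha_x}2\cot\frac{\beta_x}2
-\sum_S(S\cdot S)\csc^2\frac{\theta_S}2 .
\end{equation}
Here $x$ runs over the isolated fixed points of $g$, with rotation angles
$\alpha_x,\beta_x$, and $S$ over its fixed surfaces, with normal angles
$\theta_S$.

\begin{lemma}\label{T:nat}
For a subgroup $H$ of $Q$, the function $\F_q$ determines the equivariant
framing of $M\to M/H$. If $H$ is normal, it also determines that of
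$M/H\to N$.
\end{lemma}
\begin{proof}
The real homology of $W/H$ is the $H$-invariant part of that of $W$. So the
second function is the average of $\F_q$ over cosets of $H$. The first agrees
with $\F_q$ away from the identity, and its values sum to zero.
\end{proof}

We write $G=\pi_1(N)$ and $G'=\pi_1(N')$, and use hats for profinite
completions. An isomorphism $\Phi\co\wh G\to\wh G'$ matches the finite covers
of $N$ with those of $N'$, and identifies the deck groups of corresponding
regular covers. We say that $\Phi$ \emph{preserves framings} if corresponding
regular covers have the same equivariant framing. This is not affected by
composing $\Phi$ with an inner automorphism. By Lemma~\ref{T:nat}, it is
inherited by corresponding finite covers.

\begin{proposition}\label{T:limit}
If $\F_Q(N)=\F_Q(N')$ for all $Q$, there is an isomorphism $\wh G\to\wh G'$
that preserves framings.
\end{proposition}
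\begin{proof}
Let $Q_n$ be the quotient of $G$ by the intersection of its normal subgroups
of index at most $n$, and define $Q_n'$ likewise. By hypothesis $G'$ maps onto
$Q_n$ by a map with the same equivariant framing as $G\to Q_n$. This map
factors through $Q_n'$. By symmetry $|Q_n|=|Q_n'|$, so we have an isomorphism
$Q_n\to Q_n'$ respecting equivariant framings. By Lemma~\ref{T:nat}, the sets
of such isomorphisms form an inverse system. They are finite and non-empty, so
the inverse limit is non-empty.
\end{proof}

\section{Reduction to irreducible manifolds}\label{S:prof}

We collect the known results that we use about an arbitrary isomorphism
$\Phi\co\wh G\to\wh G'$.

\begin{enumerate}
\item[(P1)] $N$ and $N'$ have the same number of $S^1\times S^2$ summands.
Their irreducible summands correspond bijectively, so that $\Phi$ carries
$\wh{\pi_1(N_i)}$ to a conjugate of $\wh{\pi_1(N_i')}$~\cite{WZ2}.
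\item[(P2)] If $N$ is irreducible and geometric, then $N'$ has the same
geometry~\cite{WZ1}.
\item[(P3)] If $N$ is irreducible and not geometric, the closures in $\wh G$
of the groups of the JSJ pieces and tori are their completions~\cite{WZ0}.
There is a $\Phi$-equivariant isomorphism between the profinite Bass--Serre
trees of the two JSJ decompositions, and hyperbolic pieces correspond to
hyperbolic pieces. In the completed group of a hyperbolic piece, the closures
of the cusp groups form a malnormal family~\cite{WZ1,WZ2,Wi2}.
\item[(P4)] A closed Seifert fibred space with geometry $\mathbb{E}^3$, Nil or
$\widetilde{SL_2}$ is determined by its completed group, up to a homeomorphism
that may reverse orientation~\cite{Wi1}.
\item[(P5)] Consider Seifert fibred spaces, possibly with boundary, whose base
orbifolds are hyperbolic, or are one of $S^2(3,3,3)$, $S^2(2,4,4)$,
$S^2(2,3,6)$ with Euler number zero. An isomorphism between the completed
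groups of two of these preserves the closure of the group of the regular
fibre. Every finite subgroup of the completed group of the base is conjugate
into the group of a cone point~\cite{Wi1}.
\item[(P6)] Groups of compact orientable $3$-manifolds and of $2$-orbifolds
are conjugacy separable~\cite{HWZ,FR}. They are also good, that is, their
cohomology with finite coefficients is that of the completion~\cite{AFW}.
\end{enumerate}

We spell out a consequence of (P5) and (P6). Suppose the base is orientable.
Let $h$ be the regular fibre and $c_i$ the exceptional fibres, so that
$c_i^{p_i}=h$. Then $N'$ also has orientable base, as its fibre is central.
The exceptional fibres correspond bijectively, with $p_i'=p_i$. There is a
unit $\lambda\in\Zh^\times$ with
\begin{equation}\label{E:fibre}
\Phi(h)=(h')^\lambda,\qquad \Phi(c_i)\text{ conjugate to }(c_i')^\lambda .
\end{equation}
If the base is non-orientable, the covers given by the orientation covers of
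the bases correspond, since their groups are the centralisers of the fibres.

\begin{proposition}\label{T:sum}
If $\Phi$ preserves framings, so do the isomorphisms between the completed
groups of corresponding irreducible summands.
\end{proposition}
\begin{proof}
Extend a surjection $\pi_1(N_i)\to Q$ to $G$, trivially on the other free
factors. By (P1), the corresponding map on $G'$ is onto on $\pi_1(N_i')$ and
trivial on the other irreducible summands. So on each side, the cover is
obtained from the cover of the $i$th summand by attaching free orbits of
summands and of tubes $S^2\times I$. In the definition of $\F$, this adds to
$W$ free orbits of $4$-manifolds and of $1$-handles, which does not change
$\F$.
\end{proof}

Thus, for Theorem~\ref{T:main}, it suffices to show that irreducible manifolds
related by a framing preserving $\Phi$ are homeomorphic as oriented manifolds.

We shall often use that $\Zh\cap\Q=\Z$, so that a rational unit of $\Zh$ is
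$\pm1$. We also need the following arithmetic fact.

\begin{lemma}\label{T:kummer}
Suppose $B\in GL_r(\Z)$ has an eigenvalue $\beta$ that is not a root of unity.
If $\nu\in\Zh$ and the characteristic polynomial of $B^\nu\in GL_r(\Zh)$ has
coefficients in $\Z$, then $\nu\in\Z$.
\end{lemma}
\begin{proof}
Let $\beta_1,\dots,\beta_r$ be the roots of this polynomial. Together with
$\beta$, they generate a group $U$ of units in a number field $K$. Put
$u_j=\beta_j\beta^{-\nu}\in U\otimes\Zh$. Modulo any prime, $\beta^\nu$ is a
root of the polynomial, so some $u_j$ reduces to $1$.

Suppose $\nu\notin\Z$. Then each $u_j$ has infinite order. By Kummer
theory~\cite{PS}, the Galois group of $K(\zeta_m,U^{1/m})$ over $K(\zeta_m)$
has index at most $C$ in $\Hom(U,\langle\zeta_m\rangle)$, with $C$ independent
of $m$. Choose $m$ so that each $u_j$ has order greater than $rC$ in $U/U^m$.
The homomorphisms that kill some $u_j$ then make up a proportion less than
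$1/C$ of all of them. So some element of the Galois group kills no $u_j$. By
Chebotarev's theorem, it is the Frobenius element of a prime of $K(\zeta_m)$.
Modulo this prime no $u_j$ is an $m$th power, a contradiction.
\end{proof}

\section{Computation for Seifert fibred spaces}\label{S:seifert}

\begin{proposition}\label{T:seifert}
If $N$ is an irreducible Seifert fibred space and $\Phi$ preserves framings,
then $N=N'$ as oriented manifolds.
\end{proposition}
\begin{proof}
By (P2), $N'$ has the same geometry as $N$. There are three cases.

\emph{Spherical manifolds.} Here $G$ acts on $S^3$ by two orthogonal
representations. By~\eqref{E:sign} applied to $B^4$, the function
$\cot(\alpha/2)\cot(\beta/2)$ on $G\setminus\{1\}$ is the same for both.
Atiyah and Bott~\cite[proof of Theorem~7.27]{AB} show that the representations
are then equivalent. If the resulting isometry $N\to N'$ reverses orientation,
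then $\F=-\F$. In that case all the angles are $\pi$, and $N$ is $S^3$ or
$\R P^3$. Both of these admit orientation reversing homeomorphisms.

\emph{Nil and $\widetilde{SL_2}$ manifolds.} By (P4) we have $N'=\pm N$, so it
suffices to show that the Euler numbers have the same sign. Pass to
corresponding covers that are circle bundles over orientable surfaces, with
Euler numbers of absolute value at least $3$. In each, the fibre generates the
torsion of $H_1$, of order $n$, say. Take a map onto $\Z/n$ that is injective
on this torsion. The corresponding covers are circle bundles with Euler
numbers $\epsilon,\epsilon'\in\{\pm1\}$, and $\Z/n$ rotates their fibres.
By~\eqref{E:sign} for the disc bundles, a generator has framing
$-\epsilon\cot^2(\theta/2)$ on one side and $-\epsilon'\cot^2(\theta'/2)$ on
the other. The cotangents are non-zero, so $\epsilon=\epsilon'$.

\emph{Euler number zero.} The three flat manifolds with holonomy of exponent
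at most $2$ admit orientation reversing homeomorphisms, so (P4) disposes of
them. To all other manifolds (P5) applies.

Suppose first that the base is orientable. The fibration near $c_i$ rotates
the normal disc through an angle $2\pi r_i/p_i$. The oriented manifold $N$ is
determined by the fractions $r_i/p_i\in\Q/\Z$ and the genus of the base. The
genus is given by $b_1(N)$, so we have to show that $r_i\equiv r_i'$ modulo
$p_i$. This is clear if $p_i=2$, so assume that $p=p_i>2$.

As the Euler number vanishes, there is a homomorphism $\psi\co G\to\Z$ with
$\psi(h)=d>0$. By (P6), the group of the base has a finite quotient $\bar Q$
in which the cone groups embed and their non-trivial elements are pairwise
non-conjugate. Let $Q$ be the image of $G$ in $\bar Q\times\Z/dn$. The
corresponding covers are circle bundles with Euler number zero. So they bound
disc bundles on which $Q$ acts, and which have zero intersection form.

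The fixed points of $c_i\in Q$ correspond to the cosets $y\langle c_j\rangle$
for which $y^{-1}c_iy$ is a power $c_j^k$. In $\bar Q$ this gives $j=i$ and
$k\equiv1$ modulo $p$, and in $\Z/dn$ it then gives $k\equiv1$ modulo $pn$.
Hence all the fixed points have angles $2\pi r_i/p$ and $2\pi/pn$.
By~\eqref{E:fibre}, there are equally many fixed points on the side of $N'$,
with angles $2\pi\lambda r_i'/p$ and $2\pi\lambda/pn$. Thus for every $n$,
$$\cot\frac{\pi r_i}p\cot\frac\pi{pn}
=\cot\frac{\pi\lambda r_i'}p\cot\frac{\pi\lambda}{pn}.$$
The left side grows linearly with $n$. So the least absolute residue of
$\lambda$ modulo $pn$ is bounded independently of $n$. Hence $\lambda\in\Z$,
so $\lambda=\pm1$. The equation now gives $r_i\equiv r_i'$.

If the base is non-orientable, apply this to the cover given by the
orientation cover of the base. The fractions of this cover are those of $N$,
each taken twice, and its base determines that of $N$.
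\end{proof}

\section{Sol manifolds}\label{S:sol}

Let $L\cong\Z^2$, and let $A\in SL(L)$ have trace greater than $2$. Suppose
$A^k\equiv1$ modulo $n$. Then $L/nL$ acts freely by translations on the torus
bundle with fibre $(L\otimes\R)/nL$ and monodromy $A^k$. For a primitive
vector $w\in\wh L$, let $O_n(w)$ be its orbit under $A$ in $L/nL$, and let
$\F(w)$ be the equivariant framing of the translation by $w$. Put
$$\Lambda_n(w)=\frac{|O_n(w)|}{kn^2}\,\F(w).$$

\begin{lemma}\label{T:pole}
Let $n\to\infty$ through factorials, with $k\geq 3$.
\begin{enumerate}
\item If the closure of the orbit of $w$ in $\wh L$ is disjoint from $L$, then
$\Lambda_n(w)\to0$.
\item There is a primitive $v\in L$ with $\liminf|\Lambda_n(v)|>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be an open quadrant between the eigenlines of $A$. Let $v_j$,
$j\in\Z$, be the successive lattice points on the boundary of the convex hull
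of $C\cap L$, numbered so that $Av_j=v_{j+\ell}$ with $\ell>0$. Consecutive
points form a basis of $L$.

Up to orientation, our torus bundle bounds Hirzebruch's cusp resolution
$W$~\cite[\S2]{Hi}. This is a neighbourhood of a cycle of $k\ell$ holomorphic
spheres, whose self-intersections are bounded in terms of $A$. It is the
quotient by $A^k$ of an open set in the toric surface with rays $v_j$. So the
translations extend over $W$, preserving each sphere. In particular
$|\Sign(w,W)|\leq k\ell$.

Write $w\equiv mv_j+m'v_{j+1}$ modulo $nL$, with $|m|,|m'|\leq n/2$. The
rotation angles of $w$ at the $j$th crossing point are $2\pi m/n$ and
$2\pi m'/n$. If $mm'\neq0$, this point contributes
$\cot(\pi m/n)\cot(\pi m'/n)$ to~\eqref{E:sign}. If $m=0$, it lies on a fixed
sphere, which contributes $O(n^2/m'^2)$, and similarly if $m'=0$. As $j$ runs
over a residue class modulo $\ell$, the pair $(m,m')$ runs over the
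coordinates of the points of $O_n(w)$ in a fixed basis, each $k/|O_n(w)|$
times.

The quadratic form $P(u)=\det(u,Au)$ is invariant under $A$, so it is constant
modulo $n$ on $O_n(w)$. In each of our $\ell$ bases, the coefficients of $m^2$
and $m'^2$ in $P$ are non-zero. If $ay^2+by+c\equiv0$ modulo $n$ has solutions
$y_1,y_2,y_3$, then $n$ divides $a(y_1-y_2)(y_1-y_3)(y_2-y_3)$. So there is a
constant $\kappa>0$ such that, for fixed $m$, any interval of length
$\kappa n^{1/3}$ contains at most two values of $m'$. The same holds with $m$
and $m'$ exchanged.

It follows that $|O_n(w)|=O(n^{5/3})$, so the term $\Sign(w,W)$ contributes
$o(1)$ to $\Lambda_n(w)$. It also follows that the points with
$\max(|m|,|m'|)>R$ contribute at most a constant times
$$\sum_{|m|\leq n/2}\frac1{\max(1,|m|)}
\left(\frac1{\max(R,|m|)}+\frac{\log n}{n^{1/3}}\right)
=O\left(\frac{\log R}R+\frac{\log^2n}{n^{1/3}}\right).$$

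For fixed $R$ and large $n$, the remaining points are exactly the points of
$L$, with coordinates at most $R$, that lie in the closure of the orbit of
$w$. This proves~(1).

For (2), take a primitive $v\in L$ outside $\pm C$. Any $u\in L$ in the
closure of its orbit has $P(u)=P(v)$. So $u$ also lies outside $\pm C$, and
its coordinates satisfy $mm'<0$. Its contribution to $\Lambda_n(v)$ tends to
$1/(\pi^2mm')$, up to a sign given by the orientation. Thus all these
contributions have the same sign, and that of $v$ itself is among them. Taking
$R$ large proves~(2).
\end{proof}

\begin{proposition}\label{T:sol}
If $N$ is a Sol manifold and $\Phi$ preserves framings, then $N=N'$ as
oriented manifolds.
\end{proposition}
\begin{proof}
The group $G$ has a normal subgroup $L\cong\Z^2$ with quotient $\Z$ or the
infinite dihedral group. Let $L\rtimes\langle t\rangle$ be $G$ in the first
case, and its unique subgroup of index two with $b_1>0$ in the second. Let $B$
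be the action of $t$ on $L$. The same description applies to $G'$.

As $\wh L$ is the kernel of the map from the completion of
$L\rtimes\langle t\rangle$ to $\Zh$, the map $\Phi$ restricts to an
isomorphism $\varphi\co\wh L\to\wh L'$. We have
$\varphi B\varphi^{-1}=(B')^\mu$ for a unit $\mu$. By Lemma~\ref{T:kummer},
$\mu=\pm1$, and we may choose $t'$ so that $\mu=1$.

Put $A=B^2$ and $A'=(B')^2$. The cover with group
$nL\rtimes\langle t^{2k}\rangle$ corresponds to a cover of $N'$ with fibre
group $nL'$ and monodromy $(A')^k$. The translations by $w$ and $\varphi(w)$
correspond. Hence $\Lambda_n(w)=\Lambda_n'(\varphi w)$.

By Lemma~\ref{T:pole}, there is a primitive $v\in L$ such that the closure of
the orbit of $\varphi(v)$ meets $L'$. After conjugating $\Phi$ by a profinite
power of $t'$, we have $\varphi(v)\in L'$. Then $\varphi(Av)\in L'$ as well.
So $\varphi$ is rational, and hence $\varphi(L)=L'$.

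We claim that $\varphi|_L$ extends to an isomorphism $G\to G'$. This is clear
for torus bundles. In the dihedral case, let $J$ and $J'$ be the actions of
reflections. Then $\varphi J\varphi^{-1}=J'(B')^\nu$ for some $\nu\in\Zh$, and
$\nu\in\Z$ by Lemma~\ref{T:kummer}. So $\varphi$ carries a generating pair of
reflections to a generating pair. Now $G$ is the amalgam over $L$ of two Klein
bottle groups, each of which is the unique torsion-free extension of $\Z/2$ by
$L$ with the given action. The claim follows.

This isomorphism is induced by a homeomorphism, as $N$ is Haken. If it
reversed orientation, we would have $\Lambda_n'(\varphi v)=-\Lambda_n(v)$.
This is impossible, as $\Lambda_n(v)\neq0$ for large $n$.
\end{proof}

\section{Graph manifolds}\label{S:graph}

Suppose that $N$ is irreducible and not geometric. Each JSJ piece is
hyperbolic, or Seifert fibred over a hyperbolic orbifold, or the twisted
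$I$-bundle over the Klein bottle. By (P3), the pieces $Y$ and tori $T$ of $N$
correspond to pieces $Y'$ and tori $T'$ of $N'$. We get isomorphisms
$$\Phi_T\co H_1(T;\Zh)\to H_1(T';\Zh),$$
compatible with the isomorphisms between the completed groups of the pieces.
The same holds for the lifted decompositions of finite covers.

We say that $\Phi_T$ is \emph{integral} if it maps $H_1(T;\Z)$ onto
$H_1(T';\Z)$. Let $\delta_T\in\Zh^\times$ be its determinant, with $T$ and
$T'$ oriented as boundaries of corresponding pieces. Integrality and
$\delta_T$ can both be read off in any finite cover.

\begin{lemma}\label{T:piece}
Let $Y$ be a Seifert fibred piece. Then $\delta_T$ is the same for all its
boundary tori. If all the $\Phi_T$ are integral with $\delta_T=1$, they are
induced by an orientation preserving homeomorphism $Y\to Y'$.
\end{lemma}
\begin{proof}
Suppose first that the base is hyperbolic and orientable, of genus $g$. Choose
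a curve $d_j$ on each boundary torus with $d_j\cdot h=1$. Then
$$H_1(Y)=\Z^{2g}\oplus\Bigl\langle h,c_i,d_j\Bigm|p_ic_i=h,\
\textstyle\sum_j d_j=bh+\sum_i q_ic_i\Bigr\rangle,\qquad0<q_i<p_i .$$
The numbers $g$, $b$ and $(p_i,q_i)$ determine $Y$ together with its
orientation and the classes $h$ and $d_j$.

Use~\eqref{E:fibre}, and write $\Phi(d_j)=\mu_jd_j'+\nu_jh'$. Modulo $h'$ and
the $c_i'$, the only relation among the $d_j'$ is $\sum d_j'=0$. So the
$\mu_j$ are all equal, and hence so are the determinants $\lambda\mu_j$.

Under the hypotheses of the second statement, we may choose $h'=\Phi(h)$ and
$d_j'=\Phi(d_j)$. Then $\Phi(c_i)=c_i'$ in homology. The group
$\langle h,c_i\mid p_ic_i=h\rangle$ is a direct summand of $H_1(Y)$, and in it
the expression $bh+\sum q_ic_i$ is unique. Hence $b=b'$ and $q_i=q_i'$. Also
$g=g'$, by comparing Betti numbers. This gives the homeomorphism.

If the base is non-orientable, apply this to the cover given by its
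orientation cover. Each $(p_i,q_i)$ occurs there twice, and the Euler number
$b+\sum q_i/p_i$ is doubled. So $Y$ and $Y'$ have the same invariants, and
there is an orientation preserving homeomorphism inducing $\pm\Phi_T$ on each
torus. Each sign can be corrected separately, by sliding the boundary
component around an orientation reversing loop in the base.

Finally, the twisted $I$-bundle has group
$\langle a,b\mid aba^{-1}=b^{-1}\rangle$, with boundary subgroup
$\langle a^2,b\rangle$. The map $\Phi_T$ respects the involution given by
conjugation by $a$, so it is diagonal in the basis $a^2,b$. All four integral
diagonal maps are induced by homeomorphisms.
\end{proof}

\begin{proposition}\label{T:graph}
If $N$ is a non-geometric graph manifold and $\Phi$ preserves framings, then
$N=N'$ as oriented manifolds.
\end{proposition}
\begin{proof}
By Lemma~\ref{T:piece}, it suffices to show that each $\Phi_T$ is integral
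with $\delta_T=1$, and for this we may pass to finite covers. We may thus
assume that each piece is a product $F_v\times S^1$, with $F_v$ orientable of
positive genus~\cite{KL}. (Pieces $T^2\times I$ are absorbed into their
neighbours.) Let $V$ be the set of pieces, and let $h_v$ be their fibres.

We use the following construction twice. Let $Z$ be an abelian group of finite
order and of exponent dividing $n$. Suppose we are given maps to $Z$ from the
groups of the tori, which agree on each $h_v$. Let $z_v\in Z$ be the sum of
the images of the boundary curves of $F_v$. Form the central extension of
$(\Z/n)^{2V}$ by $Z$ with generators $a_v,b_v$, whose only non-trivial
commutators are $[a_v,b_v]=z_v^{-1}$. Send one pair of dual curves on $F_v$ to
$a_v$ and $b_v$. Send the other standard generators of the handles of $F_v$,
and the stable letters, to $1$. This extends the given maps to a homomorphism
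from $G$ to a finite group in which $Z$ is central.

First take $Z=\bigoplus_T H_1(T)/\langle h_u,h_v\rangle$, where $u$ and $v$
are the pieces meeting along $T$. In the resulting cover, the two fibres form
a basis of each torus. After a further cover, pulled back from the JSJ graph,
this graph has no loops or multiple edges. Rename this cover $N$. It is the
boundary of a plumbing of disc bundles over closed surfaces. The sign
$\epsilon_{uv}$ of a plumbing point is, up to a universal sign, the
intersection number of $h_u$ and $h_v$ on $T$. By~\eqref{E:fibre}, the same is
true of $N'$, and $\Phi(h_v)=(h_v')^{\lambda_v}$ for units $\lambda_v$.

Next take $Z=(\Z/n)^V$, with basis the $h_v$, where $n\geq3$. Let $Q$ be the
resulting quotient of $G$. The $Q$-cover of $N$ bounds the cover $W$ of the
plumbing branched along the zero sections. Fix adjacent pieces $u$ and $v$.
For $z=\prod h_w^{z_w}\in Z$, put
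$$\tau(z)=\sin\frac{2\pi z_u}n\,\sin\frac{2\pi z_v}n
\prod_{w\neq u,v}e^{2\pi iz_w/n}.$$
We evaluate $\sum_{z\in Z}\F(z)\tau(z)$ by means of~\eqref{E:sign}.

The space $H_2(W;\C)$ is spanned by the components of the preimage of the zero
sections, and each of these is fixed by some $h_w$. So every character of $Z$
occurring in $\Sign(z,W)$ is trivial on some $h_w$. As $\tau$ sums to zero on
each coset of $\langle h_w\rangle$, the term $\Sign(z,W)$ contributes nothing.

If $\tau(z)\neq0$, then $z_u$ and $z_v$ are non-zero. Such a $z$ has fixed
points only if $z=h_u^ah_v^b$. These are then the $|Q|/n^2$ points over the
plumbing point of $u$ and $v$, and each contributes
$\epsilon_{uv}\cot(\pi a/n)\cot(\pi b/n)$. Using the identity
$$\sum_{a=1}^{n-1}\cot\frac{\pi a}n\sin\frac{2\pi ax}n=n-2x\qquad(0<x<n),$$
we find that our sum is $\epsilon_{uv}(n-2)^2|Q|/n^2$.

The same computation applies to $N'$. There $h_w'$ maps to $h_w^{x_w}$, where
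$0<x_w<n$ and $x_w\equiv\lambda_w^{-1}$. As framings are preserved,
$$\epsilon_{uv}(n-2)^2=\epsilon_{uv}'(n-2x_u)(n-2x_v).$$
Since $|n-2x|\leq n-2$, we get $x_u,x_v\equiv\pm1$ modulo $n$. This holds for
all $n\geq3$, so $\lambda_u$ and $\lambda_v$ are $\pm1$, and $\Phi_T$ is
integral. The equation now reads
$\epsilon_{uv}=\epsilon_{uv}'\lambda_u\lambda_v$, which says that
$\delta_T=1$.
\end{proof}

\section{Hyperbolic manifolds}\label{S:hyp}

Framings play no role in this section, in which we prove the following.

\begin{theorem}\label{T:hyp}
Let $G$ and $G'$ be the groups of orientable hyperbolic $3$-manifolds of
finite volume. Let $\Phi\co\wh G\to\wh G'$ be an isomorphism that matches the
conjugacy classes of the closures of the cusp groups. Then $\Phi(G)$ is
conjugate to $G'$.
\end{theorem}

We begin with a statement about surfaces. Let $\Sigma$ and $\Sigma'$ be
compact oriented hyperbolic surfaces with geodesic boundary, possibly empty.
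Let $\Pi$ and $\Pi'$ be their fundamental groups. In such a group, finitely
generated subgroups and their double cosets are separable~\cite{Ni}, and the
centraliser of an element in the completion is the closure of its
centraliser~\cite{Mi}. We say that a family of closed geodesics \emph{fills}
if the complementary regions are discs and peripheral annuli.

\begin{proposition}\label{T:surface}
Let $\Phi\co\wh\Pi\to\wh\Pi'$ be an isomorphism that matches the conjugacy
classes of the closures of the boundary groups. Let $c_1,\dots,c_r\in\Pi$
represent distinct non-peripheral geodesics, which can be divided into two
families that each fill $\Sigma$. If each $\Phi(c_i)$ is conjugate to an
element $c_i'$ of $\Pi'$, then $\Phi(\Pi)$ is conjugate to $\Pi'$.
\end{proposition}
\begin{proof}
By the statement on centralisers, we may assume that the $c_i$ and $c_i'$ are
not proper powers. By conjugacy separability, the $c_i'$ represent distinct
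geodesics.

Let $\LL=\coprod_i\Pi/\langle c_i\rangle$ be the set of lifts of our geodesics
to the universal cover. We call these \emph{lines}. Let
$E\subset\LL\times\LL$ be the set of pairs of lines that cross, which is a
finite union of orbits. Put
$\wh\LL=\coprod_i\wh\Pi/\overline{\langle c_i\rangle}$, and let
$\wh E=\wh\Pi\cdot E$ be the closure of $E$. In each finite regular cover of
$\Sigma$, a point of $\wh\LL$ determines an oriented closed geodesic. Define
$\LL'$, $E'$ and their closures similarly. The hypothesis gives a
$\Phi$-equivariant homeomorphism $\wh\LL\to\wh\LL'$.

\emph{Step 1: this map carries $\wh E$ to $\wh E'$.} Double cosets are
separable. So in all sufficiently deep regular covers, the double cosets
corresponding to the orbits in $E$ stay distinct from each other and from the
trivial ones. In such a cover the lifted geodesics are simple, and all the
crossings of any two of them have the same sign. Hence a pair lies in $\wh E$
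exactly when its geodesics have non-zero algebraic intersection number in all
deep covers.

Now $\Phi$ matches the homology classes of these geodesics. It also multiplies
the intersection form of each cover by a unit of $\Zh$. To see this, cap off
the boundary, and use the cup product and the goodness of closed surface
groups. This proves the claim. In particular, on both surfaces every line
crosses another, so the lifted geodesics in deep covers are non-separating.

\emph{Step 2: distinct points $\ell_1,\dots,\ell_k$ of $\wh\LL$ give linearly
independent homology classes in all deep covers.} Start with a deep cover
$\Sigma_1$ in which they give distinct simple geodesics
$\gamma_1,\dots,\gamma_k$. Fix $i$, and let $S$ be the set of $j$ with
$[\gamma_j]=\pm[\gamma_i]$. The curves $\gamma_j$ with $j\in S$ are disjoint,
by Step~1. As they are homologous up to sign and non-separating, their dual
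graph is a circle. So any complementary component that misses $\del\Sigma_1$
has positive genus.

We can therefore choose a character $\chi$ of $H_1(\Sigma_1)$ of finite order
which is trivial on $\gamma_i$, and is non-trivial on each of these components
and on each $\gamma_j$ with $j\notin S$. Then
$H_2(\Sigma_1,\bigcup_S\gamma_j;\C_\chi)=0$. So the curves $\gamma_j$ with
$j\in S$ are independent in $H_1(\Sigma_1;\C_\chi)$.

In the cover defined by $\chi$, any lift of a $\gamma_j$ with $j\notin S$ has
zero $\chi$-isotypic component, as it is invariant under a deck transformation
on which $\chi\neq1$. Hence, in any linear relation among lifts of
$\gamma_1,\dots,\gamma_k$, the $i$th coefficient vanishes. Relations push
forward under coverings, so it remains to pass to a common cover for all $i$.
The same proof applies to $\wh\LL'$.

\emph{Step 3: an embedded cycle in the graph $(\wh\LL',\wh E')$ that has one
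edge in $E'$ has all its edges in $E'$.} Let $\ell_1,\dots,\ell_k$ be its
vertices, with $(\ell_1,\ell_2)\in E'$. Let $H$ be a normal subgroup of finite
index in $\Pi'$ for which they give independent classes. Write
$(\ell_j,\ell_{j+1})=x_je_j$ with $e_j\in E'$ and $x_j\in\wh H$, taking
$x_1=1$.

The lines $x_{j-1}^{-1}\ell_j$ and $x_j^{-1}\ell_j$ lie in the same
$\wh H$-orbit, and hence in the same $H$-orbit. So
$$x_{j-1}^{-1}x_j=b_j^{\alpha_j}h_j,\qquad\alpha_j\in\Zh,\quad h_j\in H,$$
where $b_j$ generates the stabiliser in $H$ of the first of these lines. The
product of these elements around the cycle is $1$. Hence
$\sum\alpha_j[b_j]$ lies in $H_1(H;\Z)$. As the $[b_j]$ are independent, each
$\alpha_j$ is rational, and so an integer. Thus all the $x_j$ lie in $H$.

\emph{Step 4.} The lines of each of the two filling families span a connected
subgraph of $(\LL,E)$, and every line crosses infinitely many lines of each
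family. So $(\LL,E)$ is connected, and remains so when any vertex is removed.
Hence any two adjacent edges lie on an embedded cycle.

After conjugating $\Phi$, some edge in $E$ maps to an edge $e'\in E'$. By
Step~3, all of $E$ then maps into $E'$. So $\Phi(g)e'\in E'$ for each
$g\in\Pi$. By separability of double cosets, $\Phi(g)e'$ lies in $\Pi'e'$. By
Step~2, the stabiliser of $e'$ in $\wh\Pi'$ is trivial. Hence
$\Phi(g)\in\Pi'$. Finally, $\Phi(\Pi)$ is a finitely generated subgroup of
$\Pi'$ which is dense, so it is all of $\Pi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hyp}]
By the theorems of Agol and Wise~\cite{Ag1,Ag2,Ws}, there is a finite cover
with $b_1\geq2$, and any class on it becomes a limit of fibred classes in a
further cover. Apply this to classes in two top-dimensional cones of the
Thurston norm that are neither equal nor opposite. As the norm is
multiplicative in covers, we obtain a cover with fibred classes $\psi_1$ and
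$\psi_2$ such that
\begin{equation}\label{E:norm}
\|\psi_1\pm\psi_2\|<\|\psi_1\|+\|\psi_2\|
\end{equation}
for both signs. By~\cite{Li1}, in a further cover the monodromy of $\psi_1$
has an eigenvalue off the unit circle on the homology of the fibre. We take
this cover to be regular, with group $G_0$, and take the $\psi_i$ to be
primitive. Write $G_0=\Pi\rtimes\langle t\rangle$, where $\Pi=\ker\psi_1$.

By Liu~\cite[Theorems 1.2 and 1.3]{Li2}, there are a unit $\mu\in\Zh^\times$
and primitive fibred classes $\psi_i'$ on $G_0'$ with
$\psi_i'\circ\Phi=\mu\psi_i$. So $\Phi$ maps $\wh\Pi$ onto $\wh\Pi'$, matching
the boundary groups. Lemma~\ref{T:kummer}, applied to the action of $t$ on
$H_1(\Pi)$, gives $\mu^{-1}\in\Z$. Changing signs if necessary, we may assume
that $\mu=1$.

Consider the pseudo-Anosov suspension flow of $\psi_2$. We claim that if
$\gamma\in G_0$ is a non-peripheral closed orbit, then $\Phi(\gamma)$ is
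conjugate into $G_0'$. Let $n=\psi_2(\gamma)$. The fixed point classes of the
$n$th power of the monodromy, counted with their indices, give an integral
combination $\mathbf{L}$ of conjugacy classes of $G_0$. The coefficient of
$\gamma$ in $\mathbf{L}$ is non-zero, because interior fixed points of a
pseudo-Anosov map are essential and lie in distinct fixed point classes.
Define $\mathbf{L}'$ in the same way for $\psi_2'$.

The value on $\mathbf{L}$ of the character of a representation of a finite
quotient is the Lefschetz number of the $n$th power of the monodromy, acting
on the twisted homology of the fibre~\cite{Ji}. Realise the representation
over a finite extension of $\Z_p$. As surface groups are good, this number can
then be computed from $\wh G_0$ and $\psi_2$. Hence $\Phi(\mathbf{L})$ and
$\mathbf{L}'$ have the same image in every finite quotient. By conjugacy
separability, no terms of $\mathbf{L}$ cancel in deep quotients. So
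$\Phi(\gamma)$ is conjugate to a term of $\mathbf{L}'$, as claimed.

By~\eqref{E:norm}, neither $\psi_1$ nor $-\psi_1$ lies in the closed fibred
cone of $\psi_2$. By Fried's theorem~\cite{Fr}, $\psi_1$ therefore takes both
signs on closed orbits. The graph of a Markov partition for the flow is
strongly connected, so it has loops at a common vertex on which $\psi_1$ has
opposite signs. Concatenating suitable powers of these gives infinitely many
closed orbits on which $\psi_1$ vanishes. Let $c\in\Pi$ be a non-peripheral
one. After conjugating $\Phi$, we have $\Phi(c)=c'\in G_0'$, and $c'\in\Pi'$
as $\psi_1'(c')=0$.

Since $\Phi(t)\in\wh\Pi't'$, each $\Phi(t^kct^{-k})$ is conjugate in
$\wh\Pi'$ to an element of $\Pi'$. As the monodromy of $\psi_1$ is
pseudo-Anosov, the elements $t^kct^{-k}$ represent distinct geodesics, and any
long enough run of them fills the fibre. By Proposition~\ref{T:surface}, after
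a further conjugation $\Phi(\Pi)=\Pi'$.

Next, any $x\in\wh G_0'$ that normalises $\Pi'$ lies in $G_0'$. To see this,
write $x=y(t')^\nu$ with $y\in\wh\Pi'$. Lemma~\ref{T:kummer}, applied to the
action on $H_1(\Pi')$, gives $\nu\in\Z$. So $y$ normalises $\Pi'$, and by
conjugacy separability it preserves every conjugacy class. Such an
automorphism is inner~\cite{Gr}, and $\wh\Pi'$ has trivial centre. Hence
$y\in\Pi'$.

Taking $x=\Phi(t)$ shows that $\Phi(G_0)=G_0'$. For any $g\in G$, write
$\Phi(g)=g'x$ with $g'\in G'$ and $x\in\wh G_0'$. Then $x$ normalises $G_0'$,
and hence also $\Pi'=G_0'\cap\wh\Pi'$. So $\Phi(G)\subset G'$. Equality holds
because $G_0$ and $G_0'$ have the same index.
\end{proof}

\section{The classification}\label{S:end}

\begin{proof}[Proof of Theorem~\ref{T:integer}]
We first show that $\Phi$ has a degree $\delta=\pm1$, and that $N=N'$ as
oriented manifolds if $\delta=1$. If $N$ is hyperbolic, this follows from
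(P2), Theorem~\ref{T:hyp} and Mostow rigidity.

Otherwise, apply Theorem~\ref{T:hyp} to each hyperbolic piece $Y$. We get a
homeomorphism $Y\to Y'$, which induces the maps $\Phi_T$ on the boundary by
the malnormality in (P3). These maps are thus integral, with a common
determinant $\pm1$. By Lemma~\ref{T:piece} and the connectedness of $N$, all
the determinants $\delta_T$ are equal to a single $\delta=\pm1$.

Suppose a Seifert fibred piece with hyperbolic base has a boundary torus on
which $\Phi$ is integral, so that $\Phi(h)=\pm h'$. Let $T$ be another of its
boundary tori. If the piece on the other side is hyperbolic, we already know
that $\Phi_T$ is integral. If not, that piece has a fibre $h_1$, not parallel
to $h$, with $\Phi_T(h_1)=\lambda_1h_1'$ for a unit $\lambda_1$. Then
$\delta\,(h\cdot h_1)=\pm\lambda_1(h'\cdot h_1')$. So $\lambda_1=\pm1$, and
$\Phi_T$ is again integral.

By connectedness, all the $\Phi_T$ are integral. If $\delta=1$,
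Lemma~\ref{T:piece} gives orientation preserving homeomorphisms of the
remaining pieces. These agree on the homology of the tori, so after an isotopy
they glue to a homeomorphism $N\to N'$.

In both cases, for corresponding covers $M$ and $M'$, the isomorphism
$H^3(M';\Z/3)\to H^3(M;\Z/3)$ given by $\Phi$ and (P6) is multiplication by
$\delta$. In the second case this follows from the Mayer--Vietoris sequences
of the profinite trees, as the connecting map $H^2(T)\to H^3(M)$ is an
isomorphism.

It remains to rule out $\delta=-1$. By Sun~\cite{Su} and Chu and
Groves~\cite{CG}, an irreducible manifold that is not a graph manifold has a
finite cover $M$ with $\Z/3$ as a direct summand of $H_1(M)$. Diagonalising
the linking form on the $3$-torsion gives an element of order $3$ with
non-zero self-linking. Equivalently, there is a class $\chi\in H^1(M;\Z/3)$
with $\langle\chi\cup\beta\chi,[M]\rangle\neq0$, where $\beta$ is the
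Bockstein. This number is the class of $(M,\chi)$ in
$\Omega_3(B\Z/3)\cong\Z/3$.

The residue of $\F_\chi(1)$ modulo $\Z$ is a homomorphism on this bordism
group. It is injective, since for $L(3,1)$ it is $\pm2\cot^2(\pi/3)=\pm2/3$
by~\eqref{E:sign}. If $\delta=-1$, the corresponding pair $(M',\chi')$ has the
opposite bordism class. So the triple covers $M_1\to M$ and $M_1'\to M'$ have
different framing invariants. This contradicts the hypothesis, because
$\F(M_1,M)=\F(M_1,N)-3\F(M,N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The condition is clearly necessary. For the converse,
Proposition~\ref{T:limit} gives an isomorphism $\Phi$ that preserves framings.
By (P1) and Proposition~\ref{T:sum}, we may assume that $N$ and $N'$ are
irreducible. Then $N$ is a Seifert fibred space, a Sol manifold or a
non-geometric graph manifold, or else it is hyperbolic or has a hyperbolic
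piece. These cases are covered by Propositions~\ref{T:seifert}, \ref{T:sol}
and~\ref{T:graph}, and by Theorem~\ref{T:integer}.
\end{proof}

Up to sign, the Fourier coefficients of $\F_q$ are the $\rho$-invariants of
Atiyah, Patodi and Singer~\cite{APS} for the irreducible representations of
$Q$. So the result can also be stated as follows.

\begin{corollary}
Let $N$ and $N'$ be closed, connected, oriented $3$-manifolds. Suppose there
is an isomorphism $\Phi\co\wh G\to\wh G'$ with
$\rho(N,\alpha\circ\Phi)=\rho(N',\alpha)$ for every continuous
finite-dimensional unitary representation $\alpha$ of $\wh G'$. Then $N$ and
$N'$ are homeomorphic as oriented manifolds.
\end{corollary}

\begin{remark}
The homeomorphism need not induce $\Phi$. For instance, all equivariant
framings of the $3$-torus vanish, so every element of $GL_3(\Zh)$ preserves
them.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ag1} I.~Agol, \textit{Criteria for virtual fibering},
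J. Topol. \textbf{1} (2008), 269--284.

\bibitem{Ag2} I.~Agol, \textit{The virtual Haken conjecture},
Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton,
\textit{$3$-manifold groups}, European Math. Soc., 2015.

\bibitem{At} M.~Atiyah, \textit{On framings of $3$-manifolds},
Topology \textbf{29} (1990), 1--7.

\bibitem{AB} M.~Atiyah and R.~Bott, \textit{A Lefschetz fixed point formula
for elliptic complexes II}, Ann. of Math. \textbf{88} (1968), 451--491.

\bibitem{APS} M.~Atiyah, V.~Patodi and I.~Singer, \textit{Spectral asymmetry
and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. \textbf{78}
(1975), 405--432.

\bibitem{AS} M.~Atiyah and I.~Singer, \textit{The index of elliptic operators
III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem{BZ} M.~Boggi and P.~Zalesskii, \textit{Characterizing closed curves
on Riemann surfaces via homology groups of coverings}, preprint.

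\bibitem{CG} M.~Chu and D.~Groves, \textit{Prescribed virtual homological
torsion of $3$-manifolds}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem{FR} B.~Fine and G.~Rosenberger, \textit{Conjugacy separability of
Fuchsian groups and related questions}, Contemp. Math. \textbf{109} (1990),
11--18.

\bibitem{Fr} D.~Fried, \textit{The geometry of cross sections to flows},
Topology \textbf{21} (1982), 353--371.

\bibitem{Fu} L.~Funar, \textit{Torus bundles not distinguished by TQFT
invariants}, Geom. Topol. \textbf{17} (2013), 2289--2344.

\bibitem{Ga} S.~Gadgil, \textit{Equivariant framings, lens spaces and contact
structures}, Pacific J. Math. \textbf{208} (2003), 73--84.

\bibitem{Gr} E.~Grossman, \textit{On the residual finiteness of certain
mapping class groups}, J. London Math. Soc. \textbf{9} (1974), 160--164.

\bibitem{HWZ} E.~Hamilton, H.~Wilton and P.~Zalesskii, \textit{Separability of
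double cosets and conjugacy classes in $3$-manifold groups}, J. London Math.
Soc. \textbf{87} (2013), 269--288.

\bibitem{He} J.~Hempel, \textit{Some $3$-manifold groups with the same finite
quotients}, preprint, 2014.

\bibitem{Hi} F.~Hirzebruch, \textit{Hilbert modular surfaces},
Enseign. Math. \textbf{19} (1973), 183--281.

\bibitem{Ji} B.~Jiang, \textit{Estimation of the number of periodic orbits},
Pacific J. Math. \textbf{172} (1996), 151--185.

\bibitem{KL} M.~Kapovich and B.~Leeb, \textit{$3$-manifold groups and
nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998), 841--852.

\bibitem{Li1} Y.~Liu, \textit{Virtual homological spectral radius of surface
automorphisms}, J. Amer. Math. Soc. \textbf{33} (2020), 1167--1227.

\bibitem{Li2} Y.~Liu, \textit{Finite-volume hyperbolic $3$-manifolds are
almost determined by finite quotient groups}, Invent. Math. \textbf{231}
(2023), 741--804.

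\bibitem{Mi} A.~Minasyan, \textit{Hereditary conjugacy separability of right
angled Artin groups and its applications}, Groups Geom. Dyn. \textbf{6}
(2012), 335--388.

\bibitem{Ni} G.~Niblo, \textit{Separability properties of free groups and
surface groups}, J. Pure Appl. Algebra \textbf{78} (1992), 77--84.

\bibitem{PS} A.~Perucca and P.~Sgobba, \textit{Kummer theory for number fields
and the reductions of algebraic numbers}, Int. J. Number Theory \textbf{15}
(2019), 1617--1633.

\bibitem{Su} H.~Sun, \textit{Virtual homological torsion of closed hyperbolic
$3$-manifolds}, J. Differential Geom. \textbf{100} (2015), 547--583.

\bibitem{Wi1} G.~Wilkes, \textit{Profinite rigidity for Seifert fibre spaces},
Geom. Dedicata \textbf{188} (2017), 141--163.

\bibitem{Wi2} G.~Wilkes, \textit{Profinite rigidity of graph manifolds and JSJ
decompositions of $3$-manifolds}, J. Algebra \textbf{502} (2018), 538--587.

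\bibitem{WZ0} H.~Wilton and P.~Zalesskii, \textit{Profinite properties of
graph manifolds}, Geom. Dedicata \textbf{147} (2010), 29--45.

\bibitem{WZ1} H.~Wilton and P.~Zalesskii, \textit{Distinguishing geometries
using finite quotients}, Geom. Topol. \textbf{21} (2017), 345--384.

\bibitem{WZ2} H.~Wilton and P.~Zalesskii, \textit{Profinite detection of
$3$-manifold decompositions}, Compos. Math. \textbf{155} (2019), 246--259.

\bibitem{Ws} D.~Wise, \textit{The structure of groups with a quasiconvex
hierarchy}, Ann. of Math. Studies \textbf{209}, 2021.

\bibitem{Xu} X.~Xu, \textit{Profinite almost rigidity in $3$-manifolds},
preprint, 2024.

\end{thebibliography}
\end{document}
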